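\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pE}{\widetilde{\mathbf{E}}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Indicator}[1]{\mathbf{1}\left[#1\right]}

\begin{document}

\title{Near-optimal population recovery from the deletion channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
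In \emph{population recovery from the deletion channel}, an unknown distribution over at most $\ell$ strings of length $n$ must be learned to total variation distance $\eps$. Each sample is a \emph{trace}: a string is drawn from the distribution, and each of its bits is deleted independently with probability $\delta$. For constant $\delta$ and $\eps$, the best previous algorithms use $\exp(\tilde O(n^{1/3})\,\ell^2)$ traces or $\exp(\tilde O(n^{1/3})\,\ell^3)$ time, while the known lower bound is $n^{\Omega(\ell)}$ traces for $\ell\le n^{0.499}$.

We show that the lower bound has essentially the right dependence on $\ell$. For every constant $\delta\in(0,1)$ we give an algorithm that uses $N/\eps^2$ traces and $N\cdot\tilde O(1/\eps^2)$ time, where
\[
N=\exp\bigl(\ell^{1+o(1)}\,\polylog\, n\bigr).
\]
No assumption is made about the strings or their weights. In particular, populations of polylogarithmic size can be learned in quasipolynomial time, and populations of size $n^{0.99}$ in subexponential time.
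\end{abstract}

\section{Introduction}\label{sec:intro}

In the \emph{population recovery} problem \cite{DRWY12,WY16} there is an unknown distribution $\mu$ supported on at most $\ell$ unknown strings in $\zo^n$. An algorithm receives independent noisy draws from $\mu$ and must output a distribution within total variation distance $\eps$ of $\mu$. When the noise erases or flips bits at a constant rate, the problem can be solved in time $\poly(n,\ell,1/\eps)$ \cite{MS13,DST16}. Ban, Chen, Freilich, Servedio and Sinha \cite{BCFSS19} introduced the version that we study here, in which each bit is \emph{deleted} with probability $\delta$ and the algorithm sees only the concatenation of the remaining bits, called a \emph{trace}.

The case $\ell=1$ is trace reconstruction \cite{BKKM04}. For constant $\delta$, a sequence of works \cite{HMPW08,DOS17,NP17,Cha21} brought its sample complexity down to $\exp(\tilde O(n^{1/5}))$, and Chen, De, Lee and Servedio \cite{CDLS24} showed that this is the limit of local statistical queries. Using nonlocal statistics, Burudgunte, Valiant and Wang \cite{BVW26} recently obtained a quasipolynomial sample bound. Subsequent preprints of OpenAI give an algorithm with time and sample complexity $\exp(\tilde O(\log^3 n))$ \cite{Ope26a} and a lower bound of $n^{\Omega(\log\log n)}$ traces \cite{Ope26b}.

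\medskip
\noindent{\bf The dependence on the population size.}
Much less is known when $\ell$ grows. For constant $\delta$ and $\eps$, Ban et al.\ \cite{BCFSS19} proved that $\exp(\sqrt n\,(\log n)^{O(\ell)})$ traces suffice, and that $n^{\Omega(\ell)}$ traces are necessary when $\ell\le n^{0.499}$. Narayanan \cite{Nar21} improved the upper bound to $\exp(\tilde O(n^{1/3})\,\ell^2)$ traces, and gave an algorithm for arbitrary weights that runs in time $\exp(\tilde O(n^{1/3})\,\ell^3)$. He asked whether both resources can be reduced to $\exp(\tilde O(n^{1/5})\,\poly(\ell))$. To our knowledge these remain the best stated bounds for worst-case populations. (Populations of random strings are much easier \cite{BCSS19}.)

It is natural to insert the new statistics of \cite{BVW26,Ope26a} into the moment method of \cite{Nar21}. As we explain in Section~\ref{sec:techniques}, this points to a sample bound of the form $\exp(\ell^2\,\polylog\,n)$. Such a bound is still quadratically far from the lower bound in the exponent, and for $\ell\ge\sqrt n$ it is no better than waiting for traces with no deletions. In this paper we show that the correct power of $\ell$ is $1$, both for samples and for time.

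\subsection{Our results}

Our main result is the following algorithm.

\begin{theorem}[Upper bound, informal version of Theorem~\ref{thm:upper}]\label{thm:informal-upper}
For every constant deletion rate $\delta\in(0,1)$, population recovery can be solved with $N/\eps^2$ traces in time $N\cdot\tilde O(1/\eps^2)$, where
\[
N=\exp\Bigl(\ell\cdot 2^{O(\sqrt{\log\ell})}\cdot\polylog\, n\Bigr).
\]
\end{theorem}

This answers Narayanan's question, with $\polylog\,n$ in place of $n^{1/5}$. The formal statement allows $\delta$ to depend on $n$. The algorithm is a nonadaptive statistical query algorithm, since it uses the traces only to estimate the probabilities of a fixed list of events.

To compare Theorem~\ref{thm:informal-upper} with a lower bound for all $\ell$ and $\eps$, we record an easy variant of the lower bound of \cite{BCFSS19}.

\begin{theorem}[Lower bound, informal version of Theorem~\ref{thm:lower}]\label{thm:informal-lower}
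For every constant $\delta\in(0,1)$ and all $2\le \ell\le n$, population recovery requires $\Omega(e^{\Omega(\ell)}/\eps^2)$ traces.
\end{theorem}

Thus the dependence on $\eps$ in our sample bound is optimal. For constant $\eps\le 1/3$, the problem has quasipolynomial time and sample complexity exactly when $\ell\le\polylog\,n$. Throughout the range $(\log n)^{\omega(1)}\le\ell\le n$, both complexities are $\exp(\ell^{1+o(1)})$. For $\ell>n$ both are $\exp(\Theta(n))$, the upper bound coming from traces with no deletions.

\subsection{Discussion and techniques}\label{sec:techniques}

\noindent{\bf Moving the evaluation point.}
We start from the idea behind the worst-case algorithm of \cite{CDLS24}, which builds on \cite{CDLSS21,Cha21}. Count the occurrences of a pattern as a subsequence of the source string, giving a gap of length $g$ the weight $z^g$. We call $z$ a \emph{node}. Traces give direct access to such a count when its nodes lie in the disc $|z-\delta|\le1-\delta$. The useful information may lie elsewhere: in \cite{CDLS24} it lies at the node $0$, which counts consecutive occurrences. Analytic continuation then transfers the information to the disc, at the price of raising the size of the signal to a power. For a general node this power is controlled by
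\[
\kappa(z)=\frac{|1-z|^2}{1-|z|^2}.
\]

\medskip
\noindent{\bf Two factors of $\ell$.}
To disentangle $\ell$ strings by the method of moments, one needs the expected products of about $2\ell$ statistics that distinguish individual strings. The signal in such a product is exponentially small in $\ell$, which Theorem~\ref{thm:informal-lower} shows to be unavoidable. But multiplying statistics also multiplies their nodes, and this can increase $\kappa$ by a factor of order $\ell$. Continuation then puts a second factor of $\ell$ in the exponent.

\medskip
\noindent{\bf Nodes that can be multiplied freely.}
The node $0$ does not suffer from this problem, since it is unchanged by multiplication. Our main observation is that it belongs to a much larger set with the same advantage. The set
\[
\Sigma=\{0\}\cup\{e^{-s}:|\im s|\le K\re s\}
\]
is closed under multiplication, and $\kappa=O(K)$ on all of it. So we look for distinguishing statistics whose nodes come from $\Sigma$, up to factors with $\kappa$ roughly $1/\ell$.

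We build them by the multiscale method of \cite{BVW26}, in which a discrepancy that is visible at one length scale is made visible at a larger one. Each step multiplies the complexity of the statistic by a constant, so for a single string one takes steps that nearly square the scale. We instead increase the scale by only a factor of $K$ per step until it reaches about $\ell^2$, which keeps the nodes in $\Sigma$. After that, long steps are harmless. There are about $\log\ell/\log K$ short steps, and balancing their cost against $K$ gives the factor $2^{O(\sqrt{\log\ell})}$.

Several ingredients appear in \cite{Ope26a} for a single string: separation from pseudo-expectations and the resulting bit-by-bit decoder, the chain of Gram vectors in the proof of Claim~\ref{clm:step}, and the use of one strip to continue all nodes at once. Claim~\ref{clm:step} is a version of the multiscale step of that paper. We prove it with a negative binomial window in place of a Gaussian, which lets us read off the nodes exactly.

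\medskip
\noindent{\bf From moments to strings.}
As in \cite{Nar21}, we recover the population by a form of Prony's method. We apply it to one random linear combination of our statistics, and use linear programming to isolate one string at a time. Because continuation loses a power, asking for accuracy $\eps$ directly would cost a large power of $1/\eps$. We therefore solve the problem only to constant accuracy, but for signed measures, and apply the solution repeatedly to the residual. This gives the factor $1/\eps^2$ and removes any need for a lower bound on the weights.

\subsection{Future work}

Our upper and lower bounds still differ by a factor of $2^{O(\sqrt{\log\ell})}\,\polylog\,n$ in the exponent. We have not optimized the power of $\log n$, and for $\ell=1$ it is worse than that of \cite{Ope26a}. The other factor seems to need a new idea:
\begin{quote}
For constant $\delta$ and $\eps$, do $\exp(\ell\,\polylog\,n)$ traces suffice for every $\ell$?
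\end{quote}
It would also be interesting to exploit structure in the population. In circular trace reconstruction \cite{NR21} the relevant population consists of the $n$ rotations of one string, and our theorem gives nothing nontrivial.

\section{Preliminaries}\label{sec:prelims}

\noindent{\bf Notation.}
Throughout, $n\ge2$, bits are indexed from $1$, $\log$ has base $2$, and $0^0=1$. The deletion rate $\delta\in(0,1)$ is known, and $\rho=1-\delta$. We identify a function $P:\zo^n\to\C$ with its multilinear expansion in variables $X_1,\dots,X_n$, and let $\|P\|_1$ be the sum of the absolute values of its coefficients. Then $|P(x)|\le\|P\|_1$ and $\|PQ\|_1\le\|P\|_1\|Q\|_1$. We use $\|\cdot\|_1$ in the same way for other polynomials, for sequences and for signed measures.

\medskip
\noindent{\bf Functionals.}
A \emph{functional of degree $k$} is a real linear functional $\Lambda$ on the real polynomials of degree at most $k$, extended linearly to complex ones. It is \emph{bounded} if it has absolute value at most $1$ on every monomial, so that $|\Lambda(P)|\le\|P\|_1$. A signed measure $\pi$ on $\zo^n$ with $\|\pi\|_1\le1$ gives the bounded functional $\pi(P)=\sum_x\pi(x)P(x)$.

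A \emph{pseudo-expectation} of degree $2D$ is a functional $\pE$ of that degree with $\pE[1]=1$ and $\pE[P^2]\ge0$ for all real $P$ of degree at most $D$. The form $\pE[P\overline Q]$ is then positive semidefinite on complex polynomials of degree at most $D$, so the Cauchy--Schwarz and triangle inequalities apply. A monomial $Y$ of degree at most $D$ has $\pE[Y]^2\le\pE[Y^2]=\pE[Y]$, so $\pE[Y]\in[0,1]$. Every monomial of degree at most $2D$ is a product of two of these, so $\pE$ is bounded.

We say that $\pE$ \emph{has prefix} $u\in\zo^d$ if it substitutes $u$ for $X_1,\dots,X_d$ and applies a pseudo-expectation in the other variables. Evaluation at a string beginning with $u$ is an example. The pseudo-expectations with a given prefix form a bounded convex set, described by one semidefinite constraint, that contains a ball of radius $n^{-O(D)}$ around the uniform distribution on the other variables. Hence the ellipsoid method \cite{GLS88} minimizes a maximum of explicitly given affine functions over this set, in time polynomial in $n^D$, the input size and the number of bits of accuracy.

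\subsection{Gap polynomials and trace statistics}

For $w\in\zo^j$, $z=(z_0,\dots,z_j)\in\C^{j+1}$ and a binary string $y$ of any length, define the \emph{gap polynomial}
\[
S_{w,z}(y)=\sum_{0=i_0<i_1<\dots<i_j<i_{j+1}=|y|+1}\ \prod_{h=1}^j\Indicator{y_{i_h}=w_h}\prod_{h=0}^j z_h^{\,i_{h+1}-i_h-1}.
\]
Its \emph{order} is $j\ge0$ and its \emph{nodes} are $z_0,\dots,z_j$. On $\zo^n$ it has degree at most $j$, and $\|S_{w,z}\|_1\le(2n)^j$ if all nodes lie in the closed unit disc.

For $g\in\{0,\dots,n\}^{j+1}$, let $T_{w,g}(x)$ be the probability that a trace of $x\in\zo^n$ has the form $*^{g_0}w_1*^{g_1}\cdots w_j*^{g_j}$, where each $*$ is an arbitrary bit. We call $T_{w,g}$ a \emph{trace statistic} of order $j$. Summing over the source positions of the $j$ specified bits gives
\[
T_{w,g}(x)=\rho^j\sum_{0=i_0<\dots<i_{j+1}=n+1}\ \prod_{h=1}^j\Indicator{x_{i_h}=w_h}\prod_{h=0}^j\Pr\bigl[\mathrm{Bin}(i_{h+1}-i_h-1,\rho)=g_h\bigr].
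\]
So $T_{w,g}$ is an explicit polynomial of degree at most $j$. The binomial theorem gives the following two-ended form of the identity used in \cite{CDLSS21,Cha21,CDLS24}.

\begin{fact}\label{fact:identity}
If $z_h=\delta+\rho u_h$ for all $h$, then $\rho^jS_{w,z}=\sum_g u_0^{g_0}\cdots u_j^{g_j}\,T_{w,g}$ on $\zo^n$.
\end{fact}

\section{Lower bound}\label{sec:lower}

Like \cite{BCFSS19}, we use mixtures of strings that contain a single $1$.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $\ell\ge2$ and $\eps\le1/3$. Any algorithm that solves population recovery with probability at least $2/3$ uses $\Omega(\rho^{-\min(\ell,n)}/\eps^2)$ traces.
\end{theorem}

\begin{proof}
Let $m=\min(\ell,n)-1$. Give the string $0^j10^{n-1-j}$ weight $2^{1-m}\binom mj$ for $0\le j\le m$. The even and odd values of $j$ define distributions $\mu_0$ and $\mu_1$. Let $p_0,p_1$ be their trace distributions. These agree on all-zero traces, and $(p_0-p_1)(0^a10^b)$ is the coefficient of $u^av^b$ in
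\[
2^{1-m}\rho\sum_{j=0}^m(-1)^j\binom mj(\delta+\rho u)^j(\delta+\rho v)^{n-1-j}
=2^{1-m}\rho^{m+1}(v-u)^m(\delta+\rho v)^{n-1-m}.
\]
Hence $\|p_0-p_1\|_1\le2\rho^{m+1}$. The two populations $\mu_\pm=\frac{1\pm3\eps}2\mu_0+\frac{1\mp3\eps}2\mu_1$ have size at most $\ell$ and total variation distance $3\eps$, so the algorithm must distinguish them. Their trace distributions satisfy
\[
\sum(\sqrt{p_+}-\sqrt{p_-})^2\le\sum\frac{(p_+-p_-)^2}{p_++p_-}=9\eps^2\sum\frac{(p_0-p_1)^2}{p_0+p_1}\le18\eps^2\rho^{m+1}.
\]
The theorem follows because squared Hellinger distance is subadditive over independent samples.
\end{proof}

\section{Upper bound}\label{sec:upper}

We now prove Theorem~\ref{thm:informal-upper}. Let
\[
M=2^{1+\sqrt{\log\ell}}\log n .
\]
All implicit constants in this section are absolute.

\begin{theorem}[Upper bound]\label{thm:upper}
There is an algorithm with the following guarantee for all $n\ge2$, $\ell\ge1$ and $\delta,\eps\in(0,1)$. Given traces from any distribution $\mu$ on at most $\ell$ strings in $\zo^n$, with probability at least $0.9$ it outputs a distribution on at most $\ell$ strings within total variation distance $\eps$ of $\mu$. It uses $N/\eps^2$ traces and $N\cdot\tilde O(1/\eps^2)$ time, where $N=\exp(\ell M^{O(1)}/\rho)$.
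\end{theorem}

For the time bound we assume that $\delta$ is a rational number with $\poly(n)$ bits.

\medskip
\noindent{\bf Overview.}
We will construct an integer $L=M^{O(1)}$, with $e^L\ge100\ell^2n$, and a family $\calF$ of at most $e^L$ real polynomials that we call \emph{features}. The family depends only on $n$ and $\ell$ and can be computed with $n^{O(L)}$ arithmetic operations. Every feature $F$ has degree at most $L$ and $\|F\|_1\le1$. Set
\[
k=2\ell L,\qquad R=e^{3kL}.
\]
We need two properties of $\calF$. The first says that the features detect a wrong bit. The second says that trace statistics control long products of features, with an exponent $\rho/L$ that loses only $\ell^{o(1)}$ in terms of $\ell$.

\begin{lemma}\label{lem:separate}
Let $x\in\zo^n$ and $1\le d\le n$, and let $\pE$ be a pseudo-expectation of degree $2L$ with prefix $(x_1,\dots,x_{d-1},1-x_d)$. Then $|\pE[F]-F(x)|\ge e^{-L}$ for some $F\in\calF$. In particular, any two distinct strings differ by at least $e^{-L}$ on some feature.
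\end{lemma}

\begin{lemma}\label{lem:products}
Let $\Lambda$ be a bounded functional of degree $k$, and suppose $|\Lambda(T)|\le\eta$ for every trace statistic $T$ of order at most $k$. Then $|\Lambda(G)|\le R\,\eta^{\rho/L}$ for every product $G$ of at most $2\ell$ features, including the empty product.
\end{lemma}

\subsection{The algorithm (proof of Theorem~\ref{thm:upper} assuming Lemmas~\ref{lem:separate} and~\ref{lem:products})}

Let $x^1,\dots,x^p$, with $p\le\ell$, be the support of $\mu$. The algorithm first draws independent uniform numbers $\alpha_F\in[-1,1]$ and forms
\[
\Phi=\frac1{|\calF|}\sum_{F\in\calF}\alpha_FF .
\]
Write $v_i=\Phi(x^i)\in[-1,1]$. For $i\ne h$, Lemma~\ref{lem:separate} shows that some $\alpha_F$ has a coefficient of absolute value at least $e^{-2L}$ in $v_i-v_h$. Hence $|v_i-v_h|<e^{-3L}$ with probability at most $e^{-L}$. So with probability at least $0.99$ the $v_i$ are pairwise at least $e^{-3L}$ apart, and we assume this from now on. The Lagrange polynomials $E_i(v)=\prod_{h\ne i}\frac{v-v_h}{v_i-v_h}$ then satisfy
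\begin{equation}\label{eq:lagrange}
\|E_i\|_1\le(2e^{3L})^\ell\le R/2 .
\end{equation}

Set $\eta=R^{-12L/\rho}$. We first solve a signed version of the problem to constant accuracy.

\begin{claim}\label{clm:round}
Let $\pi$ be a signed measure on $\{x^1,\dots,x^p\}$ with $\|\pi\|_1\le1$. Given only $\Phi$ and $\pm\eta$-accurate estimates of $\pi(T)$ for all trace statistics $T$ of order at most $k$, one can compute a signed measure $\widehat\pi$ on $\{x^1,\dots,x^p\}$ with $\|\widehat\pi-\pi\|_1\le1/2$. The time is polynomial in $R$ and the input size.
\end{claim}

\begin{proof}
The procedure is as follows.
\begin{enumerate}
\item By linear programming, find a bounded functional $\Lambda$ of degree $k$ that matches all the estimates to within $\eta$. One exists, namely $\pi$.
\item For each integer multiple $v$ of $R^{-8}$ in $[-1,1]$, use linear programming to look for a real univariate polynomial $P$ of degree less than $\ell$ such that
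\begin{equation}\label{eq:lp}
\|P\|_1\le R,\qquad P(v)=1,\qquad\bigl|\Lambda\bigl(P(\Phi)(\Phi-v)\Phi^j\bigr)\bigr|\le R^{-7}\quad(0\le j<\ell).
\end{equation}
If one is found, let $c=\Lambda(P(\Phi))$, and \emph{accept} $v$ if $|c|\ge1/(4\ell)$.
\item For each accepted $v$, put $\widehat F=\Lambda(P(\Phi)F)/c$ for all $F\in\calF$ and build a string one bit at a time. Given the current prefix $u$, compute for $b=0,1$ the minimum of $\max_F|\pE[F]-\widehat F|$ over pseudo-expectations of degree $2L$ with prefix $ub$, to within $e^{-L}/5$. Append the bit with the smaller value. Let $\widehat\pi$ give weight $c$ to the resulting string, unless that string was already found.
\end{enumerate}

Lemma~\ref{lem:products}, applied to $(\Lambda-\pi)/2$, shows that $\Lambda$ and $\pi$ differ by at most $2R^{-11}\le R^{-10}$ on every product of at most $2\ell$ features. Expanding powers of $\Phi$, we get
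\begin{equation}\label{eq:moments}
\bigl|(\Lambda-\pi)\bigl(Q(\Phi)F\bigr)\bigr|\le R^{-10}\|Q\|_1\qquad\text{whenever }\deg Q<2\ell\text{ and }F\in\calF\cup\{1\}.
\end{equation}

Write $\pi_h=\pi(x^h)$, and let $P$ be any solution of \eqref{eq:lp}. By \eqref{eq:moments} we have $|\sum_h\pi_hP(v_h)(v_h-v)v_h^j|\le2R^{-7}$ for $0\le j<\ell$. Combining these inequalities using the coefficients of $E_h$, and applying \eqref{eq:lagrange}, gives
\[
|\pi_hP(v_h)(v_h-v)|\le R^{-6}\qquad\text{for every }h.
\]
Say that $v$ is \emph{near} $i$ if $|v-v_i|\le R^{-3}$. This holds for at most one $i$. If $v$ is not near $h$, then $|\pi_hP(v_h)|\le R^{-3}$. If $v$ is near $i$, then $|P(v_i)-1|\le\ell R^{-2}$, since $|P'|\le\ell R$ on $[-1,1]$. Using \eqref{eq:moments} again, for every $F\in\calF\cup\{1\}$ we obtain
\begin{equation}\label{eq:isolate}
\begin{aligned}
|\Lambda(P(\Phi)F)-\pi_iF(x^i)|&\le1/R&&\text{if $v$ is near $i$},\\
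|\Lambda(P(\Phi)F)|&\le1/R&&\text{if $v$ is near no index}.
\end{aligned}
\end{equation}

It follows that every accepted $v$ is near some $i$, that $|c-\pi_i|\le1/R$, and that $|\widehat F-F(x^i)|\le8\ell/R\le e^{-L}/5$ for all $F$. Suppose the current prefix in Step 3 is a prefix of $x^i$. The minimum for the correct next bit is at most $e^{-L}/5$. By Lemma~\ref{lem:separate}, the minimum for the wrong bit is at least $4e^{-L}/5$. So Step 3 returns $x^i$.

Conversely, suppose $|\pi_i|\ge1/(2\ell)$, and take a grid point $v$ with $|v-v_i|\le R^{-8}$. Then $E_i(v)\ge1/2$. The polynomial $P=E_i/E_i(v)$ solves \eqref{eq:lp}, because \eqref{eq:moments} bounds the last quantity there by $2R^{-8}+2R^{-9}$. Whichever solution is found, \eqref{eq:isolate} shows that $v$ is accepted. Thus every $x^i$ either receives its weight to within $1/R$, or is omitted and has $|\pi_i|<1/(2\ell)$. This gives $\|\widehat\pi-\pi\|_1\le1/2$.

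Each optimization problem has size $n^{O(k)}\le\poly(R)$, and there are $\poly(R)$ of them.
\end{proof}

We now describe the full algorithm. Each $\mu(T)$ is the probability of an event that can be read from a trace, and there are $n^{O(k)}$ trace statistics of order at most $k$. By Hoeffding's inequality, $O(k\log n/(\eps\eta)^2)$ traces give, with probability at least $0.99$, estimates $\widehat T$ with $|\widehat T-\mu(T)|\le\eps\eta$ for all of them.

Start with $\nu_0=0$. Suppose that $\nu_t$ is supported in $\{x^1,\dots,x^p\}$, that $\|\mu-\nu_t\|_1\le2^{-t}$, and that $2^{-t}>\eps$. The numbers $2^t(\widehat T-\nu_t(T))$ are $\pm\eta$-accurate estimates for $\pi=2^t(\mu-\nu_t)$. Apply Claim~\ref{clm:round} and set $\nu_{t+1}=\nu_t+2^{-t}\widehat\pi$. Then $\nu_{t+1}$ has the same support property, and $\|\mu-\nu_{t+1}\|_1\le2^{-t-1}$. The same traces and the same $\Phi$ serve in every round.

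After $\lceil\log(1/\eps)\rceil$ rounds we have $\|\mu-\nu_t\|_1\le\eps$. Discarding negative weights and normalizing gives a distribution within $\ell_1$ distance $2\eps$ of $\mu$, that is, within total variation distance $\eps$. Since $\ln(1/\eta)=O(\ell L^3/\rho)$, the sample and time bounds follow.\footnote{Finite precision suffices. Approximating the features in $\|\cdot\|_1$, and the $\alpha_F$, to within $R^{-20}$ is absorbed by the slack in \eqref{eq:moments} and Step 3. The weights $c$ can be rounded to $O(\log R)$ bits in each round.} \qed

\subsection{Proof of Lemma~\ref{lem:separate}}\label{sec:separate}

\noindent{\bf Setup.}
A \emph{signal} is a sequence $f=(f(t))_{t\in\Z}$ of real polynomials such that $f(t)=0$ for $t\le0$, $\|f(t)\|_1\le1$, and $f(t)$ involves only variables $X_i$ with $i\le t$. The initial signal is $f_0(t)=X_t$ for $1\le t\le n$, and $f_0(t)=0$ otherwise.

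\begin{definition}\label{def:successor}
Let $f$ be a signal, let $0<2a\le\sigma\le1$, and let $m\ge1$ be an integer. Let $W$ be the $m$-fold convolution of the geometric distribution $j\mapsto a(1-a)^{j-1}$ on $\{1,2,\dots\}$, and for real $\xi$ put
\[
A_\xi(t)=\sum_jW(j)e^{\ii\xi j}f(t-j).
\]
A \emph{$(\sigma,a,m)$-successor} of $f$ is the real or imaginary part of a pointwise product $A_{\xi_1}\cdots A_{\xi_r}$ with $1\le r\le4$ and $|\xi_1|,\dots,|\xi_r|\le\sigma$.
\end{definition}

A successor is again a signal, and its degree is at most four times that of $f$.

Fix $x$, $d$ and $\pE$ as in the lemma, and write $\Delta P=\pE[P]-P(x)$. Then $|\Delta P|\le2\|P\|_1$, and every signal has $\Delta f(t)=0$ for $t<d$. For $\re s>0$ let
\[
H_f(s)=\sum_{t\ge d}\Delta f(t)\,e^{-s(t-d)} .
\]
Let $\Gamma=9\pi e^7$. We say that $f$ is \emph{$(\sigma,B)$-visible} if $|H_f(\sigma+\ii\theta)|\ge e^{-B}$ for some real $\theta$ with $|\theta|\le\Gamma\sigma$. Informally, $f$ then reveals the wrong bit at length scale $1/\sigma$. Since $|\Delta X_d|=1$ and $|\Delta X_t|\le1$, we have $|H_{f_0}(1)|\ge1-\frac1{e-1}>e^{-1}$. So $f_0$ is $(1,1)$-visible.

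\begin{claim}\label{clm:step}
There is an absolute integer constant $C>16$ with the following property. Let $0<2a\le\sigma\le1$, let $B\ge\ln(1/a)$ be an integer, and let $m=CB$. If a signal $f$ of degree at most $L/2$ is $(\sigma,B)$-visible, then some $(\sigma,a,m)$-successor of $f$ is $(a,6m)$-visible.
\end{claim}

\begin{proof}
Fix $s=\sigma+\ii\theta$ with $|\theta|\le\Gamma\sigma$ and $|H_f(s)|\ge e^{-B}$.

\medskip
\noindent\emph{Step 1: choosing a time.} Define the finite sums
\[
\Psi_t(\zeta)=\sum_{u\ge d}\Delta f(u)\,W(t-u)\,e^{-\zeta(u-d)} .
\]
They vanish for $t\le d$, they satisfy $|\Psi_t(\zeta)|\le2$ for $\re\zeta\ge0$, and $\sum_t\Psi_t(s)=H_f(s)$. We have
\[
\sum_jW(j)e^{aj/2}=\Bigl(\frac{a}{e^{-a/2}-1+a}\Bigr)^m\le2^m .
\]
Since $\sigma\ge a$, it follows that
\[
\sum_{t>d+4m/a}|\Psi_t(s)|\le2\sum_{\substack{u,j\ge0\\u+j>4m/a}}e^{-au}W(j)\le2e^{-2m}2^m\sum_{u\ge0}e^{-au/2}\le\frac8ae^{-m}\le\frac{e^{-B}}2 .
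\]
Hence there is a time $t_0$ with $d<t_0\le d+4m/a$ and
\begin{equation}\label{eq:time}
|\Psi_{t_0}(s)|\ge\frac{ae^{-B}}{8m}\ge\frac{e^{-2B}}{8m}.
\end{equation}

\medskip
\noindent\emph{Step 2: finding a product of small total frequency.} Write $P_\xi=A_\xi(t_0)$ and $I=[-\sigma,\sigma]$. Then $P_{-\xi}=\overline{P_\xi}$ and $|\Delta P_\xi|=|\Psi_{t_0}(\ii\xi)|$. Call $P_{\xi_1}\cdots P_{\xi_r}$ \emph{balanced} if $1\le r\le4$, all $\xi_h\in I$, and $|\sum_h\xi_h|\le a$. We claim that some balanced product has $|\Delta(P_{\xi_1}\cdots P_{\xi_r})|>e^{-m}$.

Suppose not. Put $\lambda=e^{-m/8}$ and $Z=\{\xi\in I:|P_\xi(x)|<\lambda\}$. We show that
\begin{equation}\label{eq:small}
|\Delta P_\xi|\le4e^B\lambda\quad\text{on a subset of $I$ of measure at least }\sigma/2 .
\end{equation}
For $\xi\in Z$ we have $|\pE[P_\xi]|^2\le\pE[P_\xi P_{-\xi}]\le\lambda^2+\lambda^8$, so $|\Delta P_\xi|\le3\lambda$. This proves \eqref{eq:small} if $Z$ has measure at least $\sigma/2$.

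Otherwise every $\omega\in I$ is a sum of two elements of $I\setminus Z$, because $I\cap(\omega-I)$ has measure at least $\sigma$. For $\xi\in I\setminus Z$ let $Q_\xi=P_\xi/P_\xi(x)$. Fix such a $\xi$, and let $q=\lceil\sigma/a\rceil\le2e^B$. Set $U_0=1$ and $U_q=Q_\xi$. For $0<h<q$ set $U_h=Q_{\xi'}Q_{\xi''}$, where $\xi',\xi''\in I\setminus Z$ have sum $h\xi/q$. If $|h-h'|\le1$, then $U_h\overline{U_{h'}}$ is either $1$ or a balanced product divided by its value at $x$, and that value has modulus at least $\lambda^4$. Therefore $|\pE[U_h\overline{U_{h'}}]-1|\le\lambda^4$, and so $\pE[|U_h-U_{h-1}|^2]\le4\lambda^4$. By Cauchy--Schwarz,
\[
|\Delta P_\xi|\le|\pE[Q_\xi]-1|\le\sum_{h=1}^q|\pE[U_h-U_{h-1}]|\le2q\lambda^2\le4e^B\lambda .
\]
This holds on all of $I\setminus Z$, which proves \eqref{eq:small}.

The function $\Psi_{t_0}/2$ is analytic and bounded by $1$ on the closed right half-plane. The Poisson inequality gives
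\[
\ln\frac{|\Psi_{t_0}(s)|}2\le\int_{-\infty}^\infty\ln\frac{|\Psi_{t_0}(\ii\xi)|}2\cdot\frac{\sigma\,d\xi}{\pi(\sigma^2+(\xi-\theta)^2)} .
\]
The kernel gives the set in \eqref{eq:small} mass at least $c_0=1/(2\pi(1+(\Gamma+1)^2))$. Together with \eqref{eq:time}, this yields
\[
-2B-\ln(16CB)\le-c_0(C/8-2)B .
\]
Since $\ln(16CB)\le B\ln(16C)$, this is false for all $B\ge1$ once $C$ is a large enough constant. So the desired balanced product exists. Let $G=A_{\xi_1}\cdots A_{\xi_r}$ be the corresponding sequence, and let $f'$ be its real or imaginary part, chosen so that $|\Delta f'(t_0)|\ge e^{-m}/2$.

\medskip
\noindent\emph{Step 3: the successor $f'$ is visible.} The number $\Delta f'(t_0)e^{-a(t_0-d)}$ is a Fourier coefficient of $\theta'\mapsto H_{f'}(a+\ii\theta')$. So for some $s'=a+\ii\theta'$ with $|\theta'|\le\pi$,
\begin{equation}\label{eq:newsignal}
|H_{f'}(s')|\ge e^{-5m}/2\ge e^{-6m}.
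\end{equation}
It remains to show that $|\theta'|\le\Gamma a$. Write $\nabla\varphi(t)=\varphi(t)-\varphi(t-1)$ and $\omega=\sum_h\xi_h$. We have
\[
G(t)=e^{\ii\omega t}\prod_{h=1}^r\Bigl(\sum_uW(t-u)e^{-\ii\xi_hu}f(u)\Bigr).
\]
The difference of the geometric distribution has $\ell_1$ norm $2a$, so $\|\nabla^jW\|_1\le(2a)^j$ for $j\le m$. Thus for $j\le m$, the $j$th difference of each factor in parentheses has norm at most $(2a)^j$ at every $t$. The $j$th difference of $e^{\ii\omega t}$ has modulus at most $a^j$. Repeated use of $\nabla(\varphi\psi)(t)=\nabla\varphi(t)\,\psi(t)+\varphi(t-1)\nabla\psi(t)$ now gives $\|\nabla^mG(t)\|_1\le(9a)^m$, and the same bound holds for $f'$. Since $\Delta f'(t)=0$ for $t<d$,
\[
\bigl|(1-e^{-s'})^mH_{f'}(s')\bigr|=\Bigl|\sum_{t\ge d}\Delta\bigl(\nabla^mf'(t)\bigr)e^{-s'(t-d)}\Bigr|\le\frac4a(9a)^m\le(9ea)^m .
\]
Finally, $|1-e^{-s'}|\ge|\theta'|/\pi$. Comparing with \eqref{eq:newsignal} gives $|\theta'|\le9\pi e^7a=\Gamma a$.
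\end{proof}

\medskip
\noindent{\bf The scales.}
Let $K=\Gamma\cdot2^{\sqrt{\log\ell}}$ and $\sigma_0=1$, and define
\begin{equation}\label{eq:scales}
\sigma_{j+1}=\begin{cases}\sigma_j/K&\text{if }\sigma_j>(2\ell)^{-2}\quad\text{(a \emph{short} step)},\\[2pt]
\sigma_j^{3/2}&\text{otherwise}\quad\text{(a \emph{long} step)}.\end{cases}
\end{equation}
In both cases $\sigma_{j+1}\le\sigma_j/2$. Let $J\ge1$ be the first index with $\sigma_J\le1/n$. Then $\sigma_J\ge1/(Kn^2)$. There are $O(1+\sqrt{\log\ell})$ short steps and $O(1+\log\log n)$ long steps, so $J=O(\log M)$. Put
\[
B_j=(6C)^j\lceil\ln(Kn^2)\rceil,\qquad m_j=CB_j,\qquad t^*=1+\lceil4B_J/\sigma_J\rceil .
\]
The quantities $K$, $4^J$, $B_J$ and $\ln t^*$ are all $M^{O(1)}$. None of them depends on $L$. We take $L$ to be a sufficiently large constant power of $M$, rounded up.

\medskip
\noindent{\bf The features.}
Consider all sequences $f_0,f_1,\dots,f_J$ in which $f_{j+1}$ is a $(\sigma_j,\sigma_{j+1},m_j)$-successor of $f_j$. For each of them, and each $\theta$ with $|\theta|\le\Gamma\sigma_J$, consider the real and imaginary parts of
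\begin{equation}\label{eq:feature}
\sigma_J\sum_{0\le t<t^*}e^{-(\sigma_J+\ii\theta)t}f_J(t).
\end{equation}
Each such polynomial $F$ has degree at most $4^J$, and $\|F\|_1\le\sigma_J/(e^{\sigma_J}-1)\le1$. Let $\calF$ consist of those for which $\theta$ and all the frequencies $\xi$ are integer multiples of $\gamma=e^{-3B_J}/(4^{J+2}t^*)$. There are at most $4J+1$ such parameters, so $|\calF|\le\exp(M^{O(1)})$. Each feature can be computed from Definition~\ref{def:successor} with $\poly(n^{4^J},t^*)$ operations. So $\calF$ has the properties listed in the overview.

By Claim~\ref{clm:step} and induction, there is a sequence in which each $f_j$ is $(\sigma_j,B_j)$-visible. Take $\theta$ witnessing this for $f_J$. The terms omitted from \eqref{eq:feature} have total norm at most $e^{-4B_J}$, and $\sigma_Jd\le1$. So the real or imaginary part $F$ of \eqref{eq:feature} satisfies
\[
|\Delta F|\ge\frac{\sigma_J}{2e}e^{-B_J}-2e^{-4B_J}\ge2e^{-3B_J}.
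\]
Now round all parameters toward zero to multiples of $\gamma$. The mean of $W$ at step $j$ is $m_j/\sigma_{j+1}\le t^*$, so each kernel $u\mapsto W(u)e^{\ii\xi u}$ changes by at most $\gamma t^*$ in $\ell_1$ norm. If $e_j$ is the largest change in $f_j(t)$, measured in $\|\cdot\|_1$, then $e_0=0$ and $e_{j+1}\le4(e_j+\gamma t^*)$. Hence $F$ changes by at most $e_J+\gamma t^*\le4^{J+1}\gamma t^*=e^{-3B_J}/4$. The rounded polynomial belongs to $\calF$ and has $|\Delta F|\ge e^{-3B_J}\ge e^{-L}$. This proves Lemma~\ref{lem:separate}. \qed

\subsection{Proof of Lemma~\ref{lem:products}}\label{sec:products}

We expand a product of features into gap polynomials, show that their nodes have small $\kappa$, and move those nodes into the disc $|z-\delta|\le\rho$. Recall that $\kappa(z)=|1-z|^2/(1-|z|^2)$ for $|z|<1$, and set $\kappa(1)=0$. With $K$ as in \eqref{eq:scales}, the set
\[
\Sigma=\{0\}\cup\{e^{-s}:|\im s|\le K\re s\}
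\]
contains $1$ and is closed under multiplication and conjugation.

\begin{claim}\label{clm:kappa}
Let $z,z'$ lie in the domain of $\kappa$.
\begin{enumerate}
\item[(a)] If $\kappa(z)\le\rho$, then $|z-\delta|\le\rho$.
\item[(b)] $\kappa(zz')\le\kappa(z)+\kappa(z')$.
\item[(c)] If $z\in\Sigma$, then $\kappa(z)\le3K$.
\end{enumerate}
\end{claim}

\begin{proof}
Part (a) follows from $|z-\delta|^2-\rho^2=\delta|1-z|^2-\rho(1-|z|^2)$. Part (b), which is close to a statement about products of discs in \cite{Nar21}, follows from Cauchy--Schwarz:
\begin{align*}
|1-zz'|\le|1-z|+|z||1-z'|&=\sqrt{\kappa(z)}\sqrt{1-|z|^2}+\sqrt{\kappa(z')}\sqrt{|z|^2-|zz'|^2}\\
&\le\sqrt{\kappa(z)+\kappa(z')}\,\sqrt{1-|zz'|^2}.
\end{align*}
Part (c) is clear for $z\in\{0,1\}$. Otherwise write $z=e^{-s}$ with $b=\re s>0$ and $|s|\le(K+1)b$. Then $|1-z|\le\min(2,|s|)$ and $1-|z|^2\ge\min(b,1/2)$. So $\kappa(z)\le2(K+1)$ if $b\le1/2$, and $\kappa(z)\le8$ otherwise.
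\end{proof}

The next claim is the continuation step.

\begin{claim}\label{clm:continue}
Let $\Lambda$ be as in Lemma~\ref{lem:products}. If $S_{w,z}$ has order at most $k$ and all its nodes have $\kappa\le L$, then $|\Lambda(S_{w,z})|\le(4n)^{k+1}\eta^{\rho/L}$.
\end{claim}

\begin{proof}
The map $z\mapsto\frac{1+z}{1-z}$ takes the unit disc onto the right half-plane, and $\re\frac{1+z}{1-z}=1/\kappa(z)$. For $\re\zeta\ge0$, define $z_h(\zeta)=1$ if $z_h=1$, and otherwise define $z_h(\zeta)$ by
\[
\frac{1+z_h(\zeta)}{1-z_h(\zeta)}=\frac{1+z_h}{1-z_h}-\frac1L+\zeta .
\]
The right side has real part at least $\re\zeta$. So $z_h(\zeta)$ is analytic and lies in the closed unit disc. It follows that $\psi(\zeta)=\Lambda(S_{w,z(\zeta)})$ is analytic and bounded by $(2n)^k$ for $\re\zeta\ge0$.

On the line $\re\zeta=1/\rho$ all nodes have $\kappa\le\rho$. There Claim~\ref{clm:kappa}(a) and Fact~\ref{fact:identity} give $|\psi(\zeta)|\le\rho^{-k}(n+1)^{k+1}\eta$. By Hadamard's three-lines theorem,
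\[
|\Lambda(S_{w,z})|=|\psi(1/L)|\le(2n)^{k+1}(\rho^{-k}\eta)^{\rho/L}.
\]
The claim follows since $\rho^{-\rho}\le2$.
\end{proof}

It remains to track the nodes through the construction of the features.

\begin{definition}
A number is \emph{$\tau$-tame} if it equals $z'z''$ with $z'\in\Sigma$ and $\kappa(z'')\le\tau$. A function on binary strings of all lengths has \emph{type $(j,\beta,\tau)$} if it is a linear combination of gap polynomials of order at most $j$, all of whose nodes are $\tau$-tame, with coefficients whose absolute values sum to at most $\beta$.
\end{definition}

By Claim~\ref{clm:kappa}, a product of $r$ numbers that are $\tau$-tame is $r\tau$-tame, and therefore has $\kappa\le3K+r\tau$. The point is that the term $3K$ does not grow with $r$.

\begin{claim}\label{clm:closure}
Let $\varphi,\varphi_1,\dots,\varphi_r$ have type $(j,\beta,\tau)$.
\begin{enumerate}
\item[(a)] $\re\varphi$, $\im\varphi$, and $y\mapsto z^{|y|}\varphi(y)$ for $z\in\Sigma$, have type $(j,\beta,\tau)$.
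\item[(b)] If $z$ is $\tau$-tame, then $y\mapsto\sum_{0\le u<|y|}z^{|y|-u-1}\varphi(y_1\cdots y_u)$ has type $(j+1,2\beta,\tau)$.
\item[(c)] For $q\ge0$, the function $y\mapsto\varphi(y0^q)$ has type $(j,(q+1)^j\beta,\tau)$.
\item[(d)] $\varphi_1\cdots\varphi_r$ has type $(rj,(2r)^{rj}\beta^r,r\tau)$.
\end{enumerate}
\end{claim}

\begin{proof}
It suffices to consider single gap polynomials, say of order $j$. For (a), conjugating a gap polynomial conjugates its nodes. Multiplying it by $z^{|y|}$ multiplies each node by $z$ and the coefficient by $z^j$. For (b), the result is the sum of the two gap polynomials obtained by appending the node $z$ and appending a $0$ or a $1$ to the pattern. For (c), we have
\[
S_{w,z}(y0^q)=\sum_{h=0}^jS_{w_1\cdots w_h,(z_0,\dots,z_h)}(y)\cdot S_{w_{h+1}\cdots w_j,(z_h,\dots,z_j)}(0^q),
\]
and the second factors have total modulus at most $\sum_h\binom q{j-h}\le(q+1)^j$.

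For (d), expand the product, and group the terms by the relative order, including ties, of the at most $rj$ chosen positions. A group is specified by listing these positions in increasing order and recording, for each, its factor and whether it equals its predecessor. So there are at most $(2r)^{rj}$ groups. A group contributes zero if two equal positions require different bits. Otherwise, each position chosen by no factor contributes a product of one node from every factor, and this product depends only on the gap in which the position lies. Each chosen position contributes one node from every factor that did not choose it, and these nodes are fixed within the group. So the group sums to a constant of modulus at most $1$ times a gap polynomial with $r\tau$-tame nodes.
\end{proof}

Fix a feature $F$, defined by $f_0,\dots,f_J$ and $\theta$. We show by induction that for $t\ge0$, the value of $f_j(t)$ at $x$ is obtained by applying a function of type $(k_j,\beta_j,\tau_j)$ to the first $t$ bits of $x000\cdots$, where $(k_0,\beta_0,\tau_0)=(1,1,2/\ell)$ and
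\[
k_{j+1}=4(k_j+m_j),\qquad\beta_{j+1}=8^{k_{j+1}}\beta_j^4,\qquad\tau_{j+1}=4\tau_j .
\]
For $j=0$ the function is $S_{1,(1,0)}$, which returns the last bit of its input and vanishes on the empty string.

For the inductive step let $a=\sigma_{j+1}$ and $|\xi|\le\sigma_j$. The sequence $A_\xi$ is obtained from $f_j$ by repeating the following $m_j$ times: apply Claim~\ref{clm:closure}(b) with $z=(1-a)e^{\ii\xi}$, and multiply by $ae^{\ii\xi}$. Since $2a\le1$, this does not increase $\beta_j$. The node $z$ is $(2/\ell)$-tame by our choice of scales \eqref{eq:scales}:
\begin{itemize}
\item In a short step, $|\xi|\le Ka\le K\ln\frac1{1-a}$, so $z\in\Sigma$.
\item In a long step, $\kappa(z)\le(a+|\xi|)^2/a\le4\sigma_j^2/\sigma_j^{3/2}\le2/\ell$.
\end{itemize}
Parts (d) and (a) of Claim~\ref{clm:closure} complete the induction. Since $J=O(\log M)$, both $k_J$ and $\ln\beta_J$ are $M^{O(1)}$.

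To pass from $f_J$ to \eqref{eq:feature}, use part (a) with $z=e^{-(\sigma_J+\ii\theta)}$, which lies in $\Sigma$ because $K\ge\Gamma$. Then use part (b) with $z=1$, and part (c) with $q=t^*-n\ge0$. After multiplying by $\sigma_J$ and taking the real or imaginary part, we find that $F$ is the restriction to $\zo^n$ of a function of type $(L,e^L,2\cdot4^J/\ell)$.

By part (d), any product $G$ of at most $2\ell$ features is the restriction of a function of type $(k,(4e\ell)^k,4^{J+1})$. This includes the empty product, which is the gap polynomial of order $0$ with node $1$. All nodes in the expansion have $\kappa\le3K+4^{J+1}\le L$. Applying Claim~\ref{clm:continue} to each term, and using $e^L\ge100\ell^2n$, we get
\[
|\Lambda(G)|\le(4e\ell)^k(4n)^{k+1}\eta^{\rho/L}\le R\,\eta^{\rho/L}.
\]
This proves Lemma~\ref{lem:products}, and with it Theorem~\ref{thm:upper}. \qed

\end{document}
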